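# Hypergraph k-cut with O(n^{k+1}) minimum cut computations, and a tight bound on the number of minimum k-cut-sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $k$, we give a deterministic algorithm that finds a minimum $k$-cut of a weighted $n$-vertex hypergraph using $O(n^{k+1})$ minimum $(S,T)$-cut computations. The previous deterministic bound, due to Chandrasekaran and Chekuri, was $O(n^{8k})$. The best randomized running time was $\tilde O(mn^{2k-2})$ for $m$ hyperedges. The main ingredient is a proof that a hypergraph has $O(n^k)$ minimum $k$-cut-sets. This bound is tight, improves on $O(n^{2k-2})$, and answers a question of Beideman, Chandrasekaran and Wang. The weights and the sizes of the hyperedges are unrestricted.

## 1. Introduction

Let $G=(V,E,w)$ be a weighted hypergraph with $n$ vertices, $m$ edges and size $p=\sum_e|e|$. Parallel edges are allowed. We may assume that every edge has positive weight and at least two vertices.

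For a partition $\mathcal P$ of $V$, let $\delta(\mathcal P)$ be the set of edges meeting at least two parts. The *cost* of $\mathcal P$ is $w(\delta(\mathcal P))$. A *cut-set* is any set of the form $\delta(\mathcal P)$, where $\mathcal P$ may have any number of parts.

Fix $k\ge2$, and let $\lambda_k$ be the least cost of a partition into $k$ nonempty parts. The cut-set of an optimal partition is a *minimum $k$-cut-set*. We count cut-sets because there can be exponentially many optimal partitions, as a single spanning edge shows.

Let $\tau(n,p)\ge n+p$ bound the time needed to find a minimum $(S,T)$-cut in a hypergraph with at most $n$ vertices and size at most $p$. This is one maximum flow computation on $O(n+p)$ arcs [13].

### Previous results

- **Deterministic algorithms.** Chandrasekaran and Chekuri [3] gave the first deterministic polynomial-time algorithm for every fixed $k$. It takes $O(n^{8k}\tau(n,p))$ time, which to our knowledge is still the best deterministic bound for general $k$. There are special algorithms for $k=3$ [18], and for $k=4,5$ through submodular partitioning [10, 15].
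- **Randomized algorithms.** Chandrasekaran, Xu and Yu [4] obtained time $\tilde O(pn^{2k-1})$. Fox, Panigrahi and Zhang [6] improved this to $\tilde O(mn^{2k-2})$.
- **Counting.** The randomized algorithms show that there are $O(n^{2k-2})$ minimum $k$-cut-sets. A cycle has $\binom nk$. Beideman, Chandrasekaran and Wang [1, Section 6] asked whether the upper bound can be improved to $O(n^k)$.
- **Graphs.** Gupta, Harris, Lee and Li [8] proved the $O(n^k)$ bound for graphs; see [19] for refinements. Li and Vaughn [14] gave a deterministic $n^{k+O(1)}$-time algorithm. Vaughn [16] reached $\tilde O(n^{k-1})$ for $k\ge3$ and polynomially bounded integer weights.

The two graph algorithms use the fact that some part of an optimal partition has boundary at most $2\lambda_k/k$. In a hypergraph, every part can have boundary $\lambda_k$.

### New results

**Theorem 1.** For every fixed $k\ge2$, a minimum $k$-cut of a weighted hypergraph can be found deterministically in time $O(n^{k+1}\tau(n,p))$.

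**Theorem 2.** For every $k\ge2$ there is a constant $c_k$ such that every weighted hypergraph on $n\ge k$ vertices has at most $c_kn^k$ cut-sets of weight at most $\lambda_k$. In particular, the maximum number of minimum $k$-cut-sets is $\Theta(n^k)$.

The algorithm is strongly polynomial when implemented with a strongly polynomial flow algorithm. For polynomially bounded integer weights, deterministic almost-linear maximum flow [2] gives time $n^{k+1}(n+p)^{1+o(1)}$. Since $p\le mn$, this also beats the randomized bound of [6] when $k\ge5$ and $m$ is polynomial in $n$.

We claim no algorithmic improvement for $k\le3$. Our proof does not give an explicit $c_k$, and the algorithm does not need to know it.

### Method

The algorithm is a best-first search over partial partitions. It uses the ranking technique of Lawler [12] and of Vazirani and Yannakakis [17]. Theorem 2 bounds the number of partitions it visits.

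To prove Theorem 2, we use random contraction with exponential clocks, as Gupta, Lee and Li [9] did for graphs. In place of their extremal bound on small cuts, we use a new argument that counts bridges in the random sample (Section 4). We then study a minimal counterexample.

- Sections 5 and 6 show that a constant fraction of its cut-sets consist, approximately, of one common set together with edges that occur rarely.
- Section 7 shows that $k$ sampled edges approximately locate the rare part. This leaves only $O(n^k)$ cut-sets, a contradiction.

The last step uses a second-moment argument familiar from work on sunflowers. It plays the role that tree packing plays in Karger's $O(n^{\lfloor2\alpha\rfloor})$ bound on $\alpha$-minimum cuts [11].

## 2. Preliminaries

For $X\subseteq V$, let $\delta(X)$ be the set of edges meeting both $X$ and $V\setminus X$. Put $d(X)=w(\delta(X))$.

For $\Gamma\subseteq E$, the *components of $\Gamma$* are those of $(V,\Gamma)$, and $c(\Gamma)$ is their number. An edge *crosses* $\Gamma$ if it meets at least two components. The hypergraph $G/\Gamma$ is obtained by contracting each component and keeping the crossing edges. An edge $e\in\Gamma$ is a *bridge* if it crosses $\Gamma-e$.

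**(F1)** If a cut-set $F=\delta(\mathcal P)$ is disjoint from $\Gamma$, then each component of $\Gamma$ lies in a part of $\mathcal P$. Hence every edge of $F$ crosses $\Gamma$, and $F$ is a cut-set of $G/\Gamma$.

**(F2)** The set $\Gamma$ has fewer than $n$ bridges. Indeed, when its edges are inserted one at a time, each bridge reduces the number of components.

Given rates $u_e>0$, give each edge an independent exponential clock of rate $u_e$. The *sample* $\Gamma_t$ consists of the edges whose clocks ring by time $t$. Thus $\Pr[\Gamma_t\cap F=\emptyset]=\exp(-t\,u(F))$ for every fixed edge set $F$.

We use two standard theorems.

**Efron–Stein inequality [5].** If $\Gamma$ contains each $e$ independently with probability $\pi_e$, then every real function $x$ satisfies
$$\operatorname{Var}x(\Gamma)\le\sum_e\pi_e(1-\pi_e)\,\mathbb E\big[(x(\Gamma+e)-x(\Gamma-e))^2\big].$$

**Gomory–Hu trees for symmetric submodular functions [7].** For every hypergraph there is a tree on $V$ with the following property. For any $a\ne b$, deleting a suitable edge of the $a$–$b$ path splits $V$ into a minimum cut separating $a$ from $b$.

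## 3. The algorithm

We prove Theorem 1 assuming Theorem 2.

A *state* is an ordered partition $\pi=(V_1,\dots,V_j,R)$ into nonempty parts, with $j\ge0$. Its *children* are the states
$$(V_1,\dots,V_j,U,R\setminus U),\qquad\emptyset\ne U\subsetneq R.$$
Let $G[R]$ consist of the edges contained in $R$. The child given by $U$ has cost $\operatorname{cost}(\pi)+d_{G[R]}(U)$.

For disjoint nonempty $S,T\subseteq R$, the *cell* $(\pi,S,T)$ is the set of children with $S\subseteq U\subseteq R\setminus T$. One minimum $(S,T)$-cut computation finds a cheapest member of a cell. We keep cells in a priority queue, keyed by the cost of this member.

To *open* $\pi$, write $R=\{v_1,\dots,v_q\}$. For $2\le i\le q$, insert the cells
$$(\pi,\{v_1,\dots,v_{i-1}\},\{v_i\})\quad\text{and}\quad(\pi,\{v_i\},\{v_1,\dots,v_{i-1}\}).$$
These cells partition the children of $\pi$.

**Algorithm.** Open the state $(V)$, and then repeat the following steps.

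1. Remove a cell $(\pi,S,T)$ of least key. Let $\pi'$ be its stored cheapest member, given by $U$. We say that $\pi'$ is *visited*.
2. If $G-\delta(\pi')$ has at least $k$ components, output $\delta(\pi')$ and stop.
3. List $R\setminus(S\cup T)$ as $x_1,\dots,x_h$. For each $i$, insert the subcell whose sets agree with $U$ on $x_1,\dots,x_{i-1}$ and disagree with it on $x_i$. These subcells partition the old cell minus $\pi'$.
4. Open $\pi'$.

**Correctness.** Fix an optimal partition $(V_1,\dots,V_k)$, and put $\pi_j=(V_1,\dots,V_j,V_{j+1}\cup\dots\cup V_k)$. Each $\pi_j$ has cost at most $\lambda_k$, and visiting $\pi_{k-1}$ stops the algorithm.

At the start of any iteration, consider the first unvisited state among $\pi_1,\dots,\pi_{k-1}$. Its parent has been opened, so it lies in a cell of the queue. Hence the queue is nonempty, and every visited state has cost at most $\lambda_k$. No state is visited twice. The algorithm therefore stops, and its output is optimal.

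**Running time.** Let $\pi'$ be a visited state other than the last. Then $G-\delta(\pi')$ has fewer than $k$ components, and the parts of $\pi'$ are unions of them. So at most $k^k$ such states share a cut-set. By Theorem 2 there are at most $k^kc_kn^k+1$ iterations. Each creates at most $3n$ cells, and each cell takes $O(\tau(n,p))$ time. ∎

The rest of the paper proves Theorem 2.

## 4. Components of a random sample

**Lemma 3.** For all $k,r\ge2$ and $\varepsilon\in(0,1)$ there is a constant $C=C(k,r,\varepsilon)$ with the following property. Let $(V,E,w)$ be a hypergraph on $n$ vertices, and let $\rho>0$. Let $\mathcal A$ be a family of vertex sets, closed under taking subsets, such that:

1. $d(X)\ge\rho$ for every nonempty $X\in\mathcal A$;
2. $w(\delta(X_1)\cup\dots\cup\delta(X_{k-1}))\ge k\rho$ whenever the $X_i$ are disjoint and nonempty and their union is in $\mathcal A$.

Suppose that $u_e\ge w_e$ for all $e$, and that $u_e\ge2w_e$ when $|e|>r$. Then the number $x_t$ of components of $\Gamma_t$ that belong to $\mathcal A$ satisfies
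$$\mathbb Ex_t\le Cn\exp(-(1-\varepsilon)\rho t)\qquad(t\ge0).$$
If all edges have size at most $b$, then also $\operatorname{Var}x_t\le b^2n$.

**Proof.** Adding $e$ changes $x_t$ by at most $|e|$, and only if $e$ is crossing. By Efron–Stein, the variance is at most $b^2$ times the expected number of bridges. The variance bound follows from (F2).

For the expectation, scale so that $\rho=1$, and put $\gamma=\varepsilon/3$. Call a component *alive* if it is in $\mathcal A$. Adding an edge never increases the number of alive components. We may therefore assume that $u_e=w_e$ for $|e|\le r$ and $u_e=2w_e$ otherwise.

An edge $e$ with $|e|\le r$ is *pending* for $\Gamma$ if it meets $j_e\ge2$ components whose union is in $\mathcal A$. A pending edge is *weak* if the edges meeting at least two of these $j_e$ components have total weight less than $1-\gamma$.

Define the following functions of $t$, all referring to $\Gamma_t$:
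$$a=\mathbb Ex_t,\qquad D=\mathbb E\sum_{A\text{ alive}}d(A),\qquad W=\mathbb E\sum_{e\text{ pending}}w_e,$$
$$W_0=\mathbb E\sum_{e\text{ weak}}w_e,\qquad Y=\mathbb E\sum_{e\text{ pending}}w_e\gamma^{2-j_e}.$$
They are differentiable, since $\Gamma_t$ is a finite Markov chain. We have $D\ge a$ and $W\le Y\le\gamma^{-r}W$.

*Step 1: two differential inequalities.* Suppose a crossing edge meets $j$ alive components. Sampling it reduces their number by $j$, unless the merged component is alive. In that case $j\ge2$, and the reduction is $j-1\ge j/2$. Edges of size greater than $r$ have doubled rates, so
$$a'\le-D+W.\tag{1}$$

An edge that is not pending never becomes pending, and $j_e$ never increases. If $e$ is pending and not weak, then $j_e$ drops at rate at least $1-\gamma$. Each drop multiplies the term of $e$ in $Y$ by at most $\gamma$. Since $(1-\gamma)^2\ge1-2\gamma$,
$$Y'\le-(1-2\gamma)Y+\gamma^{-r}W_0.\tag{2}$$

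*Step 2: there are few weak bridges.* Call $e\in\Gamma$ a *weak bridge* if it is weak for $\Gamma-e$. Such an edge lies in an alive component of $\Gamma$. We claim that an alive component $A$ contains at most $(2k+1)d(A)/\gamma$ weak bridges.

Fix a root vertex in $A$. For each weak bridge $e\subseteq A$, let $O_e$ be the component of $\Gamma-e$ containing the root, and let $X_e=A\setminus O_e$.

The sets $X_e$ are nonempty, distinct and laminar. To see this, take two such bridges $e\ne f$. The edge $f$ lies inside $X_e$ or inside $O_e$.

- If $f\subseteq X_e$, then $O_e\cup e\subseteq O_f$, so $X_f\subsetneq X_e$. The case $e\subseteq X_f$ is symmetric.
- If $f\subseteq O_e$ and $e\subseteq O_f$, then $X_e\subseteq O_f$, so $X_e\cap X_f=\emptyset$.

Say that an edge *straddles* $X\subseteq A$ if it meets both $X$ and $A\setminus X$. By weakness, the edges straddling $X_e$ have total weight less than $1-\gamma$.

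Let $X$ be a minimal member of the laminar family. Since $d(X)\ge1$, the edges of $\delta(A)$ whose intersection with $A$ lies in $X$ weigh more than $\gamma$. Minimal members are disjoint, so the forest of the laminar family has at most $d(A)/\gamma$ leaves.

Split this forest into maximal paths in which each set is the only child of the next. Each path starts at a leaf or at a node with at least two children, so there are at most $2d(A)/\gamma$ paths. Cut each path into blocks of $k$ consecutive sets, leaving fewer than $k$ sets over.

A block $X_1\subsetneq\dots\subsetneq X_k$ gives $k-1$ nonempty pieces $X_{i+1}\setminus X_i$. By hypothesis 2, the union of their boundaries weighs at least $k$. The edges that straddle some $X_i$ weigh less than $k(1-\gamma)$. Each remaining boundary edge belongs to $\delta(A)$, and its intersection with $A$ lies inside one piece. These remaining edges weigh more than $k\gamma$.

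Pieces of different blocks are disjoint, so there are at most $d(A)/(k\gamma)$ blocks. The number of sets is thus at most $d(A)/\gamma+2kd(A)/\gamma$, as claimed.

*Step 3: from bridges to pending edges.* A pending edge has not been sampled. Since $z\exp(-z)\le1-\exp(-z)$,
$$\begin{aligned}
tw_e\Pr[e\text{ pending for }\Gamma_t]
&=tw_e\exp(-tw_e)\Pr[e\text{ pending for }\Gamma_t-e]\\
&\le\Pr[e\in\Gamma_t\text{ and }e\text{ pending for }\Gamma_t-e].
\end{aligned}$$
The same holds with "weak" in place of "pending". Summing over $e$, and using (F2) and Step 2, gives
$$tW\le n,\qquad tW_0\le(2k+1)D/\gamma.\tag{3}$$

*Step 4: conclusion.* Put $\Phi=\gamma a+Y$ and $t_0=(2k+1)\gamma^{-r-3}$. For $t\ge t_0$, inequalities (1)–(3) give
$$\Phi'\le-\gamma D+\gamma Y-(1-2\gamma)Y+\gamma^2D\le-(1-3\gamma)\Phi.$$
Also $\Phi(t_0)\le2n$ by (3). This proves the bound for $t\ge t_0$. For $t<t_0$ it follows from $a\le n$ by increasing $C$. ∎

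## 5. A minimal counterexample

Call a pair $(G,\lambda)$ with $\lambda\ge0$ *admissible* if every partition into $k$ nonempty parts costs at least $\lambda$. The condition is vacuous if $G$ has fewer than $k$ vertices. Contraction preserves admissibility.

Suppose that Theorem 2 fails for $k$. For each $\nu=1,2,\dots$, choose an admissible pair with more than $\nu n^k$ cut-sets of weight at most $\lambda$, with $n$ as small as possible. There are at most $n^n$ cut-sets, so $n\to\infty$.

**Conventions.** Asymptotic notation now refers to $\nu\to\infty$. A *constant* is independent of $\nu$. Assertions are made for all sufficiently large $\nu$, and we may pass to subsequences.

Among the cut-sets of weight at most $\lambda$, discard those that omit some edge of size greater than $n-k+1$. Each comes from a partition in which one part contains all but at most $k-2$ vertices. So only $O(n^{k-2})$ cut-sets are discarded.

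Let $\mathcal F$ be the remaining family. Then $|\mathcal F|/n^k\to\infty$. Call a subfamily *dense* if it has $\Omega(|\mathcal F|)$ members. In probabilities and expectations, $F$ is uniform in $\mathcal F$ and independent of all samples.

By minimality and (F1), at most $\nu c(\Gamma)^k$ members avoid a nonempty set $\Gamma\subseteq E$. The discarded fraction is $o(n^{-2})$, so
$$\Pr[F\cap\Gamma=\emptyset]\le(1+n^{-2})\,(c(\Gamma)/n)^k\qquad\text{for every }\Gamma\subseteq E.\tag{4}$$

Put
$$f_e=\Pr[e\in F],\qquad z_e=\frac{|e|-1}{n},\qquad y_e=1-z_e.$$
Taking $\Gamma=\{e\}$ in (4) gives
$$1-f_e\le(1+n^{-2})y_e^k,\qquad\text{and hence}\qquad f_e\ge z_e-n^{-2}\ge\frac{|e|}{3n}.\tag{5}$$

For a constant $P$, define the set of *rare* edges
$$L_P=\{e:f_e\le P/n\}.$$
By (5), these edges have size at most $3P$.

Edges that contain almost all vertices may account for almost all of $\lambda$. The next lemma separates them off and finds the scale of the remaining weight.

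**Lemma 4.** The weights and $\lambda$ can be scaled so that the following statements hold for some constants $\eta\in(0,1)$, $P_0$ and $C_0$.

- **(a)** For every constant $\gamma>0$ there is a set $B$ of edges, each of size greater than $n/2$, such that $\mathbb E\,w(B\setminus F)\le\gamma$ and $\lambda-w(B)$ is at most a constant.
- **(b)** For every constant $P$, we have $\mathbb E\,w(F\cap L_P)\le C_0$ and $w(L_P)\le2C_0n$.
- **(c)** $\Pr[w(F\cap L_{P_0})\ge\eta]\ge\eta$.

**Proof.** Put $y_*=1/(8k^{k-1})$ and $\theta=y_*/(16k)$. Call an edge *short* if $|e|\le1/\theta$, and *medium* if $1/\theta<|e|\le n-k+1$. All other edges have $f_e=1$.

The *short degree* of a vertex is the total weight of the short edges containing it. Let $V_0$ consist of the $\lceil(1-\theta)n\rceil$ vertices of least short degree. Let $\mu$ be the largest short degree in $V_0$. At least $\theta n$ vertices have short degree at least $\mu$.

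Choose $V$ or $V_0$ with equal probability, and draw $k-1$ distinct vertices uniformly from the chosen set. Let $h_e$ be the probability that none of them is in $e$. Making the drawn vertices singleton parts gives a $k$-partition. Therefore $\sum_ew_e(1-h_e)\ge\lambda\ge\sum_ew_ef_e$. With $\Delta_e=h_e-(1-f_e)$, this says
$$\sum_ew_e\Delta_e\le0.\tag{6}$$
Edges with $f_e=1$ have $\Delta_e\ge0$. We bound $\Delta_e$ for the other edges.

*Short edges.* By (5), $f_e\ge kz_e-O(n^{-2})\ge(k-1)|e|/(2n)$. A union bound gives
$$1-h_e\le\frac{(k-1)|e|}{2n}+\frac{k|e\cap V_0|}{|V_0|}.$$
So short edges contribute at least $-k\mu$ to (6).

*Medium edges with $y_e\le y_*$.* Here $ny_e\ge k$. Given the previous draws, which avoided $e$, each draw from $V$ avoids $e$ with probability at least $(ny_e-k+1)/n\ge y_e/k$. Hence
$$\Delta_e\ge\frac{y_e^{k-1}}{2k^{k-1}}-2y_e^k\ge\frac{y_e^{k-1}}{4k^{k-1}}.$$

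*Medium edges with $y_e>y_*$.* Each draw from either set hits $e$ with conditional probability at most
$$\frac{|e|}{(1-2\theta)n}\le\frac{1+\theta}{1-2\theta}\,z_e\le(1+4\theta)z_e.\tag{7}$$
This bound holds for every medium edge. For $y_e>y_*$ it gives
$$h_e\ge(y_e-4\theta z_e)^{k-1}\ge y_e^{k-1}(1-4k\theta z_e/y_*)=y_e^{k-1}(1-z_e/4).$$
By (5), $1-f_e\le y_e^{k-1}(1-z_e/2)$. Hence $\Delta_e\ge z_ey_e^{k-1}/4$.

Combining these bounds with (6),
$$\sum_{e\text{ medium}}w_ez_ey_e^{k-1}\le4k^k\mu.\tag{8}$$

For a constant $y\in(0,1/2]$, put $B_y=\{e:y_e<y\}$. Its edges have $z_e>1/2$, so (5) and (8) give
$$\mathbb E\,w(B_y\setminus F)\le16k^ky\mu.\tag{9}$$
Every edge outside $B_y$ is short or medium. Drawing the $k-1$ vertices from $V_0$, and using (7) and (8), gives
$$\lambda-w(B_y)\le k\mu+2k\sum_{\substack{e\text{ medium}\\y_e\ge y}}w_ez_e\le(k+8k^{k+1}y^{1-k})\mu.\tag{10}$$

If $\mu=0$, then (9) and (10) force every member of $\mathcal F$ to equal $B_y$, which is impossible. Scale so that $\mu=1$. Part (a) now follows by taking $y$ small.

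By (9) and (10), $\mathbb E\,w(F\setminus B_{1/2})\le C_0$ for a constant $C_0$. Edges of bounded size are not in $B_{1/2}$, and $f_e\ge1/(2n)$ for all $e$. This proves (b). It also shows that the short edges outside $L_P$ have total weight at most $C_0n/P$.

For (c), sample the short edges with rates $w$ at time $1$. A vertex of short degree at least $1$ is non-isolated with probability at least $1/2$. So the expected number of components is at most $(1-\theta/4)n$.

Deleting the sampled edges outside $L_{P_0}$ adds at most $C_0n/(\theta P_0)$ components in expectation. For a large constant $P_0$, the resulting set $\Gamma\subseteq L_{P_0}$ has $\mathbb E\,c(\Gamma)\le(1-\theta/5)n$. By (4),
$$\mathbb E\exp(-w(F\cap L_{P_0}))\le\Pr[F\cap\Gamma=\emptyset]\le1-\theta/6.$$
Take $\eta=\theta/12$. If (c) failed, the left side would exceed $(1-\eta)\exp(-\eta)\ge1-2\eta=1-\theta/6$. ∎

## 6. Finding a common part

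We keep the scaling of Lemma 4.

**Lemma 5.** For every constant $\beta\in(0,1)$ there are a constant $J$, a set $K\subseteq E\setminus L_J$, and a dense family $\mathcal F'\subseteq\mathcal F$ with the following property. With $\ell=\lambda-w(K)$, every $F\in\mathcal F'$ satisfies
$$\max\{\eta,\ell-\beta\}\le w(F\cap L_J)\le w(F\setminus K)\le\ell+\beta.$$

**Proof.** We sample the rare edges for slightly longer than the others. Inequality (4) then forces many components with cheap pieces to escape all the other sampled edges. The non-rare edges that meet $k-1$ such components will supply $K$.

*Step 1: parameters.* Put
$$M=\frac{4C_0}{\eta},\qquad\kappa=\frac{\beta}{k+1},\qquad\xi=\frac{\kappa}{M+1},\qquad\gamma=\frac{\xi\kappa}{3k+8}.$$
By Lemma 4(a), choose $B$ with $\mathbb E\,w(B\setminus F)\le\gamma\eta/4$. Put $\Lambda=\lambda-w(B)$, and let $\Lambda^*\ge0$ be a constant with $\Lambda\le\Lambda^*$.

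Pass to a diagonal subsequence on which $\mathbb E\,w(F\cap L_P)$ converges for every positive integer $P$. The limits are nondecreasing in $P$ and at most $C_0$. So there is an integer $J\ge P_0$ such that, for every constant integer $P\ge J$,
$$\mathbb E\,w(F\cap(L_P\setminus L_J))\le\gamma\eta/4.$$

We will choose a large constant $s$, and then a large constant integer $P\ge J$. The constants $\alpha,g,C_1,C_2$ below depend on neither. Put
$$S=L_P,\qquad R=E\setminus(B\cup S).$$
The sets $B,S,R$ partition $E$. Since $\mathbb E\,w(F\setminus B)\le\Lambda^*+1$,
$$w(R)\le(\Lambda^*+1)n/P.\tag{11}$$

By Lemma 4(c) and three applications of Markov's inequality, at least an $\eta/4$ fraction of $\mathcal F$ satisfies
$$\eta\le w(F\cap L_J)\le M,\qquad w(B\setminus F)\le\gamma,\qquad w(F\cap(S\setminus L_J))\le\gamma.$$
By pigeonhole, for some $\sigma\in[0,M]$ a subfamily $\mathcal F_1$ of these also satisfies
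$$\sigma\le w(F\cap L_J)\le\sigma+\gamma,$$
and has $|\mathcal F_1|\ge\alpha|\mathcal F|$, where $\alpha=\eta/(4(M/\gamma+1))$. Its members have $w(F\cap R)\le\Lambda+\gamma-\sigma$.

*Step 2: the sample.* Let $\Gamma_S$ be a sample of $S$ at time $t=(1+\xi)s$, with rates $w$ on $L_J$ and $2w$ on $S\setminus L_J$. Let $\Gamma_R$ be an independent sample of $R$ at time $s$, with rates $w$. Put $\Gamma=\Gamma_S\cup\Gamma_R$ and $\Theta=\Lambda+\xi\sigma$. Note that $\Theta+8\gamma\le\Lambda^*+2$.

Let $\mathcal H$ be the event that $F\in\mathcal F_1$ and $F\cap\Gamma=\emptyset$. Then
$$\Pr[\mathcal H]\ge\alpha\exp\big(-t(\sigma+3\gamma)-s(\Lambda+\gamma-\sigma)\big)\ge\alpha\exp(-s(\Theta+7\gamma)).\tag{12}$$

*Step 3: grouping the components of $\Gamma_S$.* For $|A|\le n/k$, define the *price* of $A$ as the smaller of
$$\min_{\emptyset\ne X\subseteq A}w(S\cap\delta(X))\qquad\text{and}\qquad\frac1k\min_{X_1,\dots,X_{k-1}}w\Big(S\cap\bigcup_i\delta(X_i)\Big).$$
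The second minimum is over disjoint nonempty subsets of $A$. An empty minimum is $\infty$. The set $A$ has *type 1* if the first expression attains its price, and *type 2* otherwise.

Put $\rho^*=\Lambda^*+3$. For $0<\rho\le\rho^*$, the sets of price at least $\rho$ satisfy the hypotheses of Lemma 3 in $(V,S,w)$. Apply that lemma with $r=3J$, $b=3P$ and $\varepsilon=\gamma/\rho^*$, and use Chebyshev's inequality. For each constant $\rho\in[0,\rho^*]$, with probability $1-o(1)$,
$$\#\{\text{components of }\Gamma_S\text{ of price}\ge\rho\}\le C_1n\exp(-(\rho-\gamma)t).\tag{13}$$
We take $C_1\ge1$, so the case $\rho=0$ is trivial.

Divide the components of price less than $\rho^*$ into *groups*, according to their type and their *level*. The level is the price rounded down to a multiple of $\gamma$. The number of groups is at most a constant $g$.

A *tuple* is an ordered list of $k-1$ distinct components from one group. For a tuple $Z$, let $R(Z)$ be the set of edges of $R$ that meet at least one of its components. If the group has level $\rho$, then
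$$w(R(Z))\ge\Lambda-k(\rho+\gamma).\tag{14}$$
To see this, choose one subset from each component for type 1, or $k-1$ subsets of one component for type 2, attaining the price. Together with the nonempty remainder of $V$, they form a $k$-partition. Its cost is at least $\lambda$ and at most $w(B)+k(\rho+\gamma)+w(R(Z))$.

Call a component *untouched* if it meets no edge of $\Gamma_R$. For a given group, let $x$ be its size and $N$ its number of untouched members. The group is *cheap* if its level satisfies $k\rho\le\sigma+\kappa$. It is *persistent* if it is cheap and
$$N\ge\exp(-\kappa s)\,x\qquad\text{and}\qquad N\ge2k.$$
Let $\mathcal E$ be the event that no group is persistent. This event depends only on the samples.

*Step 4: given $\mathcal H$, a persistent group is likely.* Consider a group of level $\rho$. It has $N^{k-1}-O(n^{k-2})$ tuples of untouched components. By (14), their expected number given $\Gamma_S$ is at most $x^{k-1}\exp(-s(\Lambda-k\rho-k\gamma))$. With (13) and $t=(1+\xi)s$, this gives
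$$\mathbb E\big[xN^{k-1}/n^k\big]\le C_1^k\exp\big(-s(\Lambda+\xi k\rho-3k\gamma)\big)+o(1).$$

If the group is not cheap, use $N^k\le xN^{k-1}$ and $\xi k\rho\ge\xi\sigma+\xi\kappa$. If it is cheap, then on $\mathcal E$ we have
$$N^k\le\exp(-\kappa s)\,xN^{k-1}+(2k)^k,$$
and $\kappa=\xi(M+1)\ge\xi\sigma+\xi\kappa$. Since $\xi\kappa-3k\gamma=8\gamma$, in both cases
$$\mathbb E\big[(N/n)^k\mathbf 1_{\mathcal E}\big]\le C_1^k\exp(-s(\Theta+8\gamma))+o(1).$$

Every component of $\Gamma$ either is an untouched component of $\Gamma_S$ or contains an edge of $\Gamma_R$. So $c(\Gamma)$ is at most the sum of $N$ over all groups, plus the following three terms.

- The number of components of $\Gamma_S$ larger than $n/k$. This is at most $k$.
- The number of price at least $\rho^*$. By (13), this is at most $C_1n\exp(-s(\Theta+8\gamma))$ with probability $1-o(1)$.
- The quantity $\min\{|\Gamma_R|,n\}$. By (11), its expectation is at most $s(\Lambda^*+1)n/P$.

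Each of these three terms $v$ satisfies $(v/n)^k\le v/n$. There are at most $g+3$ terms in all, so
$$\mathbb E\big[(c(\Gamma)/n)^k\mathbf 1_{\mathcal E}\big]\le C_2\big(\exp(-s(\Theta+8\gamma))+s/P\big)+o(1).$$

Now fix $s$ so that
$$10C_2\exp(-\gamma s)\le\alpha\qquad\text{and}\qquad g2^k\exp(-\kappa s)\le1/4.$$
Then fix $P\ge J$ so that $s/P\le\exp(-s(\Lambda^*+2))$. By (4) and (12),
$$\Pr[\mathcal H\cap\mathcal E]\le2\,\mathbb E\big[(c(\Gamma)/n)^k\mathbf 1_{\mathcal E}\big]\le5C_2\exp(-s(\Theta+8\gamma))\le\tfrac12\Pr[\mathcal H].\tag{15}$$

*Step 5: choosing $K$.* Call a tuple $Z$ *far* from $F$ if $w(R(Z)\setminus F)>k\kappa$, and *near* otherwise. Put $a=2^{-k}\exp(-(k-1)\kappa s)$.

Condition on $\mathcal H$, $F$ and $\Gamma_S$. Then $\Gamma_R$ is a sample of $R\setminus F$. So a far tuple is untouched with probability at most $\exp(-k\kappa s)$. By Markov's inequality, the probability that some nonempty group has at least $ax^{k-1}$ untouched far tuples is at most $g2^k\exp(-\kappa s)\le1/4$.

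A persistent group has at least $(N/2)^{k-1}\ge2ax^{k-1}$ untouched tuples. Combine this with (15). Given $\mathcal H$, with probability at least $1/4$, some persistent group has at least $ax^{k-1}$ near tuples.

Choose a uniformly random cheap group among those that have a tuple, if there is one. Then choose a uniformly random tuple $Z$ from it. This choice uses only $\Gamma_S$ and fresh randomness, so without conditioning it is independent of $F$. We have shown that
$$\Pr[F\in\mathcal F_1,\ Z\text{ is defined and near }F]\ge\frac{a}{4g}\Pr[\mathcal H]=\Omega(1).$$
Hence some fixed value of $Z$ is near every member of a dense family $\mathcal F'\subseteq\mathcal F_1$.

Put $K=B\cup R(Z)$. Since $Z$ comes from a cheap group, (14) gives
$$\ell=\Lambda-w(R(Z))\le\sigma+\kappa+k\gamma\le\sigma+\beta.$$
Thus $w(F\cap L_J)\ge\max\{\eta,\ell-\beta\}$ for $F\in\mathcal F'$. Finally,
$$w(F\setminus K)\le\lambda-w(K)+w(K\setminus F)\le\ell+\gamma+k\kappa\le\ell+\beta.\qquad∎$$

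## 7. Completing the proof of Theorem 2

Put $\varepsilon=1/(10k^2)$. Apply Lemma 5 with $\beta=\varepsilon\eta/(4k)$, and write $L=L_J$. Then $\ell\ge\eta-\beta\ge\eta/2$.

Multiply all weights by $k/\ell\le2k/\eta$. Now every $k$-partition costs at least $k$ in $G-K$, and $w(L)=O(n)$ by Lemma 4(b). Every $F\in\mathcal F'$ satisfies
$$k-\varepsilon/2\le w(F\cap L)\le w(F\setminus K)\le k+\varepsilon/2.\tag{16}$$
In particular, $w(F\setminus(K\cup L))\le\varepsilon$.

For $D\subseteq L$ we have $\mathbb E\,w(F\cap D)\le Jw(D)/n$. Since $\mathcal F'$ is dense, Markov's inequality gives a constant $\zeta>0$ with the following property.

**(∗)** If $D\subseteq L$ and $w(D)\le2\zeta n$, then at least half the members of $\mathcal F'$ satisfy $w(F\cap D)\le\varepsilon$.

### Step 1: most rare edges are unlikely to cross a sample

Sample $G-K$ with rates $u=w$ on $L$ and $u=2w$ elsewhere. Let $\mathcal A$ consist of the sets of size at most $n/k$ all of whose nonempty subsets have cut value at least $1$ in $G-K$. Lemma 3 applies with $\rho=1$ and $r=3J$.

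At most $k$ components are larger than $n/k$. At most $k-2$ other components lie outside $\mathcal A$, because $k-1$ of them would give a $k$-partition of cost less than $k$.

The function $\mathbb E\,c(\Gamma_t)$ decreases at rate at least $\sum_{e\in L}w_e\Pr[e\text{ crosses }\Gamma_t]$, and this sum is nonincreasing in $t$. Integrating over $[t-1,t]$ gives, for $t\ge1$,
$$\sum_{e\in L}w_e\Pr[e\text{ crosses }\Gamma_t]\le\mathbb E\,c(\Gamma_{t-1})\le C_3n\exp(-(1-\varepsilon)t)+2k.$$
Here $C_3$ is a constant independent of $t$.

Call $e\in L$ *fragile* if $\Pr[e\text{ crosses }\Gamma_t]\le\exp(-(1-2\varepsilon)t)$. For constant $t$, the other edges of $L$ have total weight at most $C_3n\exp(-\varepsilon t)+O(1)$. Fix a constant $t\ge1$ that makes this at most $\zeta n$.

### Step 2: a fragile edge locates almost one unit of weight

**Claim.** There is a constant $C_4$ such that each fragile edge $e$ has a set $U(e)\subseteq L$ with $w(U(e))\le C_4$ and
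$$w(F\cap U(e))\ge1-5\varepsilon\qquad\text{whenever }e\in F\in\mathcal F'.\tag{17}$$

*Proof.* Take a maximal collection $F_1,\dots,F_q$ of members of $\mathcal F'$ that contain $e$ and satisfy $w(F_i\cap F_j\cap L)<1-5\varepsilon$ for $i\ne j$. Put $U(e)=L\cap\bigcup_iF_i$. Then (17) holds by (16) for members of the collection, and by maximality for the others.

It remains to bound $q$, and we may assume $q\ge1$. Let
$$Y=\sum_{i=1}^q\exp(t\,u(F_i\setminus K))\,\mathbf 1[\Gamma_t\cap F_i=\emptyset].$$
Then $\mathbb EY=q$. By (16), $u(F_i\setminus K)\le k+1$, and $u((F_i\cap F_j)\setminus K)\le1-3\varepsilon$ for $i\ne j$. Hence
$$\mathbb EY^2=\sum_{i,j}\exp\big(t\,u((F_i\cap F_j)\setminus K)\big)\le q\exp((k+1)t)+q^2\exp((1-3\varepsilon)t).$$

If $Y>0$, then $e$ crosses $\Gamma_t$, by (F1). Fragility and the inequality $\Pr[Y>0]\ge(\mathbb EY)^2/\mathbb EY^2$ therefore give
$$\exp((1-2\varepsilon)t)\le\frac{\exp((k+1)t)}{q}+\exp((1-3\varepsilon)t).$$
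This bounds $q$ by a constant. ∎

### Step 3: $k$ edges locate almost all the weight

Define the *load* of $f\in L$ as the total weight of the fragile edges $e$ with $f\in U(e)$. Then
$$\sum_{f\in L}w_f\operatorname{load}(f)\le C_4w(L)=O(n).$$
So, for a large constant $C_5$, the edges of load greater than $C_5$ have total weight at most $\zeta n$.

Let $D$ consist of these edges and the non-fragile edges of $L$. By (∗), the family
$$\mathcal F''=\{F\in\mathcal F':w(F\cap D)\le\varepsilon\}$$
is dense. Put $L'=L\setminus D$. For $e\in L'$, define
$$U'(e)=U(e)\setminus D,\qquad Q(e)=\{e'\in L':w(U'(e)\cap U'(e'))>\varepsilon\}.$$
Double counting gives
$$\varepsilon\,w(Q(e))\le\sum_{f\in U'(e)}w_f\operatorname{load}(f)\le C_4C_5.\tag{18}$$

**(∗∗)** No $F\in\mathcal F''$ contains edges $e_1,\dots,e_{k+1}\in L'$ with $e_i\notin Q(e_j)$ for all $j<i$.

Otherwise, by (17), the sets $F\cap U'(e_i)$ would each weigh at least $1-6\varepsilon$. Their pairwise intersections would weigh at most $\varepsilon$. This gives
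$$w(F\cap L)\ge(k+1)(1-6\varepsilon)-\binom{k+1}2\varepsilon>k+\varepsilon,$$
contrary to (16).

Draw $e_1,\dots,e_k$ independently from $L'$, with probabilities proportional to weight. Put $Q=\bigcup_iQ(e_i)$. Say that $F\in\mathcal F''$ is *captured* if $w((F\cap L')\setminus Q)\le\varepsilon$.

Fix $F\in\mathcal F''$. Call draw $i$ *successful* if the set
$$(F\cap L')\setminus\bigcup_{j<i}Q(e_j)$$
either weighs at most $\varepsilon$ or contains $e_i$. Each draw is successful with conditional probability at least $\varepsilon/w(L)$.

If all $k$ draws are successful, then $F$ is captured. Otherwise $e_1,\dots,e_k$, together with any edge of $(F\cap L')\setminus Q$, would violate (∗∗).

Hence some outcome captures at least
$$|\mathcal F''|\,(\varepsilon/w(L))^k=\Omega(|\mathcal F|/n^k)$$
members, a number that tends to infinity. Fix such an outcome. By (18), $w(Q)=O(1)$. Every captured $F$ satisfies $w(F\setminus(K\cup Q))\le3\varepsilon$.

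### Step 4: a $k$-partition that is too cheap

Let $H=G-K-Q$. Distinct cut-sets come from distinct partitions. So the number of partitions of cost at most $3\varepsilon$ in $H$ tends to infinity.

Take a Gomory–Hu tree of $H$. Suppose that $h$ of its edges define cuts of value at most $3\varepsilon$. Deleting them leaves $h+1$ vertex classes, and no cut of value at most $3\varepsilon$ splits a class. Thus at most $(h+1)^{h+1}$ partitions cost at most $3\varepsilon$, and so $h\to\infty$.

Root the tree. The subtrees below these $h$ edges form a laminar family of $h$ distinct nonempty sets. This family contains either $\sqrt h$ pairwise disjoint sets or a chain of $\sqrt h$ sets. In the second case, take the differences of consecutive sets. In both cases we obtain at least $\sqrt h-1$ disjoint nonempty sets $X$ with $d_H(X)\le6\varepsilon$.

The edges of $Q$ have size at most $3J$. Summing over these disjoint sets,
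$$\sum_Xw(Q\cap\delta(X))\le3Jw(Q)=O(1).$$
So all but $O(1)$ of them satisfy $w(Q\cap\delta(X))\le\varepsilon$.

Choose $k-1$ such sets. Together with the nonempty remainder of $V$, they form a $k$-partition. Its cost in $G-K$ is at most $7(k-1)\varepsilon<k$. But every $k$-partition costs at least $k$ in $G-K$.

This contradiction proves Theorem 2, and with it Theorem 1. ∎
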